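# BRAVO for long closed lines of many-server queues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the BRAVO effect (Balancing Reduces Asymptotic Variance of Outputs) for a closed line of $N$ Markovian stations, for instance many-server queues. The stations may differ, provided none is a bottleneck. As $N\to\infty$, the long-run variance-to-mean ratio of the output is asymptotic to $\sqrt\pi/4$ times an explicit skewness of order $N^{-1/2}$. The rescaled cumulant generating function of the output converges to the Derrida–Lebowitz function, whatever the stations. Both limits were previously known only for exactly solvable models.

## 1 Introduction

Let $N_{\rm dep}(0,t]$ count the departures from a queueing system. The long-run variability of the output is measured by
$$\mathcal D=\lim_{t\to\infty}\frac{\operatorname{var}N_{\rm dep}(0,t]}{\mathrm E\,N_{\rm dep}(0,t]}.\tag{1.1}$$
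Nazarathy and Weiss [19] found that for $M/M/1/K$ with large $K$ this ratio is near $1$, except at equal arrival and service rates, where it is near $2/3$. They named this effect BRAVO. It also occurs in critical $GI/G/1$ queues [2]. Daley, van Leeuwaarden and Nazarathy [4] showed that it persists for $M/M/s/K$ in the QED (Quality and Efficiency-Driven) regime, and remarked that a mathematical explanation was missing. These results concern a single queue. The variability of flows in critical networks is listed as open in [18].

An $M/M/s/K$ queue is a closed cycle of two stations, one of which holds the unused places. We study cycles of $N$ stations containing $M$ customers, the usual model of a production line with constant work in process. When station $n$ holds $X_n=k$ customers, it serves at total rate $\mu_n(k)$, where
$$0=\mu_n(0)<\mu_n(1)\le\mu_n(2)\le\cdots.$$
An $s$-server station has $\mu_n(k)=\mu\min(k,s)$. The line is stationary, $N_{\rm dep}$ counts departures from station $N$, and $\lambda^*$ is the throughput. Besides $\mathcal D$ we consider
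$$\Lambda(\alpha)=\lim_{t\to\infty}t^{-1}\log \mathrm E\,e^{\alpha N_{\rm dep}(0,t]}.$$

A general formula shows why balancing matters. Extend the station index periodically and define *heights* by
$$H_0(t)=N_{\rm dep}(0,t],\qquad H_n(t)=H_{n-1}(t)-X_n(t).$$
A service at station $n$ raises $H_n$ and its periodic copies by one; write $H+e_n$ for the result. Give each station a *clock*, a unit Poisson process of points $(t,v)\in\mathbb R\times(0,\infty)$. A point triggers a service if $v\le\mu_n(H_{n-1}-H_n)$. Because $\mu_n$ is nondecreasing, two height processes driven by the same clocks keep their order. We call this the *comparison principle*.

Put $G(H)=\lim_{t\to\infty}\{\mathrm E_HH_0(t)-\lambda^*t\}$. Then $u_n=G(H+e_n)-G(H)$ is the eventual gain in output from one extra service at station $n$. The comparison principle gives $0\le u_n\le1$. The process $G(H(t))-\lambda^*t$ is a martingale and $G(H)-H_0$ is bounded, so
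$$\sum_{n=1}^N\mu_n(X_n)u_n=\lambda^*,\qquad \mathcal D=\frac1{\lambda^*}\sum_{n=1}^N\mathrm E\big[\mu_n(X_n)u_n^2\big].\tag{1.2}$$
The shares $\bar u_n=\mathrm E[\mu_n(X_n)u_n]/\lambda^*$ add to one, and the Cauchy–Schwarz inequality gives
$$1/N\le\textstyle\sum_n\bar u_n^2\le\mathcal D\le1.$$
If one station has nearly the whole share, then $\mathcal D\approx1$. Spreading the shares makes a reduction possible. We find its exact size for long lines: $\mathcal D$ has order $N^{-1/2}$, strictly between the two extremes.

Identical single-server stations form the totally asymmetric exclusion process on a ring. For that model Derrida, Evans and Mukamel [7] computed the variance, and Derrida and Lebowitz [8] computed $\Lambda$. Derrida and Appert [6] conjectured that the limiting form of $\Lambda$ is shared by the whole Kardar–Parisi–Zhang (KPZ) class. The variance has since been analysed in other solvable models, among them the $q$-boson process [21] and the KPZ equation on a circle [9].

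No exact solution is known for many-server stations. For zero-range processes on the infinite lattice, Balázs, Komjáthy and Seppäläinen [3] obtained the order of the fluctuations under a condition that $\min(k,s)$ violates when $s\ge2$. Limit theorems are available when the asymmetry tends to zero [11]. Theorem 1 below proves the Derrida–Appert conjecture for closed lines of queues, without solvability and without homogeneity.

The proof first treats an open line, by adding small random shifts to the customers' times and bounding their effect. It then transfers the result to the closed line and lets $t\to\infty$ uniformly in $N$. Several ideas are borrowed:

- Comparison with a better understood model, and the passage from Brownian to general profiles by monotonicity, follow [20] and [1].
- The shifted line is analysed by the energy-solution method of [10, 12].
- The pairing of two independent profiles appears in [9].

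Section 2 states the results. Sections 3 and 4 treat the open and the closed line, and Section 5 concludes. The appendix contains estimates for functionals of Poisson processes.

## 2 Main result

Let $\xi_1,\dots,\xi_N$ be independent, with
$$\Pr\{\xi_n=k\}\propto\frac{\lambda^k}{\mu_n(1)\cdots\mu_n(k)},\qquad k\ge0.$$
The stationary law of $(X_n)$ is that of $(\xi_n)$ conditioned on $\sum\xi_n=M$. Choose $\lambda$ so that $\mathrm E\sum\xi_n=M$. Let $K_2$ and $K_3$ be the second and third cumulants of $\sum\xi_n$, and set
$$S=(K_3-K_2)/K_2^{3/2}.$$

We consider a sequence of lines with $N\to\infty$; the rates and $M$ may depend on $N$. We assume that there are constants $c>0$ and $k_0$ such that, for all $N$, $n$ and $k$,
$$\lambda\ge c,\qquad \mu_n(1)\ge c,\qquad \mu_n(k_0)\ge\lambda+c,\qquad \mu_n(k)\le1/c,\tag{2.1}$$
$$|K_3-K_2|\ge cN.\tag{2.2}$$
Condition (2.1) excludes bottlenecks. The two conditions give $K_2\asymp N$ and $|S|\asymp N^{-1/2}$.

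**Theorem 1.** *Assume (2.1) and (2.2), and let $N\to\infty$.*

*(a) The variance-to-mean ratio satisfies*
$$\mathcal D=\frac{\sqrt\pi}{4}\,|S|\,\big(1+o(1)\big).$$

*(b) There is a finite convex function $\mathcal G$ on $\mathbb R$, the same for all such sequences, such that for each real $z$ and $\alpha=z\operatorname{sgn}(S)/\sqrt{2\pi K_2}$,*
$$\Lambda(\alpha)-\alpha\lambda^*=\frac{\lambda|S|}{\sqrt{8\pi}\,K_2}\big(\mathcal G(z)+o(1)\big).$$

In particular, $\mathcal G$ is the function computed for single-server stations in [8], with its linear term removed. In terms of polylogarithms,
$$z=-\mathrm{Li}_{3/2}(y),\qquad \mathcal G(z)=\mathrm{Li}_{3/2}(y)-\mathrm{Li}_{5/2}(y),\qquad -1<y<1.\tag{2.3}$$
Our proof of existence and universality does not use (2.3).

Write $m_n=m_n(\lambda)=\mathrm E\xi_n$, $\tau_n=m_n'(\lambda)$ and $\gamma_n=m_n''(\lambda)$. Then $K_2=\lambda\sum\tau_n$ and $K_3-K_2=\lambda^2\sum\gamma_n$. For $s$ servers of unit rate,
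$$m(\lambda)=\lambda+C_s(\lambda)\,\frac{\lambda}{s-\lambda},$$
where the Erlang delay probability $C_s$ is increasing and convex [16]. Hence $m''>0$. For many-server stations with a bounded number of servers, (2.2) therefore follows from (2.1).

For single servers, the theorem shows directly that balancing reduces the variance.

**Corollary 2.** *For single-server lines satisfying (2.1) and $M/N\to\rho$,*
$$\liminf\sqrt N\,\mathcal D\ge\tfrac12\sqrt{\pi\rho/(1+\rho)}.$$
*The bound is attained when all service rates are equal.*

*Proof.* Here $K_2=\sum v_n$ with $v_n=m_n(1+m_n)$. Also $K_3-K_2=\sum f(v_n)$ with $f(v)=v(\sqrt{1+4v}-1)$. The function $f$ is convex, so $\sqrt N S\ge f(\bar v)/\bar v^{3/2}$, where $\bar v=K_2/N$. This ratio increases with $\bar v$, and $\bar v\ge(M/N)(1+M/N)$. Both inequalities are equalities for equal rates. ∎

The QED regime of [4] gives another explicit case. Take identical stations with $s$ unit-rate servers and $\lambda\to s-\beta\sqrt s$, where $\beta>0$. As $s\to\infty$, the variable $(\xi_n-s)/\sqrt s$ converges, with all moments, to the Halfin–Whitt law [13]. That law has density proportional to $\exp(-\beta x-\frac12x^2\mathbf 1\{x<0\})$. With $\Phi$ the standard normal distribution function, we obtain
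$$\lim_{s\to\infty}\lim_{N\to\infty}\sqrt N\,\mathcal D=-\frac{\sqrt\pi}4\,\frac{k'''(\beta)}{k''(\beta)^{3/2}},\qquad k(\beta)=\log\Big(\frac1\beta+\frac{\Phi(\beta)}{\Phi'(\beta)}\Big).$$

We now describe the scaling behind Theorem 1. Let $\bar m_n,\bar\tau_n,\bar\gamma_n$, for $n\in\mathbb Z$, be the partial sums of the periodically extended sequences, equal to zero at $n=0$. Put
$$L=\bar\tau_N,\qquad A=\sqrt{K_2/2},\qquad T=\frac{K_2}{\sqrt2\,\lambda|S|},\qquad J=\frac{NT}L,\qquad \varsigma=-\operatorname{sgn}S.$$
Then $L\asymp N$, $A\asymp N^{1/2}$ and $T\asymp J\asymp N^{3/2}$. Moreover,
$$\lambda L=2A^2,\qquad \frac{J|\bar\gamma_N|A}{2NL^2}=\frac14.\tag{2.4}$$
Define the scaled height field
$$\mathfrak h_N(r,x)=\frac{\varsigma}{A}\big(H_n(t)-\lambda t+\bar m_n\big),\qquad t=rT,\quad n=\max\{i:\bar\tau_i\le t+xL\}.\tag{2.5}$$
It is $1$-periodic in $x$, because $\bar m_N=M$.

The *open line* has stations $n\in\mathbb Z$ with the same periodic rates but independent clocks. It is stationary, with Poisson flows of rate $\lambda$, and $H_0(0)=0$. Let $\mathfrak h_N^{\rm op}$ be its field (2.5).

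Let $\mathcal L$ be the directed landscape [5]. Let $\mathfrak h(0,\cdot)$ be an independent two-sided Brownian motion of variance $2$, and for $r>0$ put
$$\mathfrak h(r,y)=\max_x\{\mathfrak h(0,x)+\mathcal L(x,0;y,r)\}.$$
This is the stationary KPZ fixed point [17].

**Proposition 3** (Open line). *The field $\mathfrak h_N^{\rm op}$ converges in law to $\mathfrak h$, locally uniformly on $[0,\infty)\times\mathbb R$.*

For $1$-periodic functions write $\langle f,g\rangle=\sup_x\{f(x)+g(x)\}$. Let $B$ be an independent Brownian bridge on $[0,1]$ of variance $2$, extended periodically.

**Proposition 4** (Closed line, finite horizon). *For each $r>0$, the variable $Z_N(r)=\langle\mathfrak h_N(r,\cdot),B\rangle$ converges in law, and with all exponential moments, to a variable $Z(r)$. The law of $Z(r)$ does not depend on the sequence of lines.*

Throughout, $C$ denotes constants independent of $N$. The norm $\|\cdot\|$ is the $L^2$ norm unless marked otherwise.

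## 3 Proof of Theorem 1: the open line

Here we regard the functions $H_n(\cdot)$ as a Markov chain in $n$. By Burke's theorem, a stationary station read backwards in time is a station of the same kind, with its departures as arrivals.

Fix $\kappa>0$, and let $W$ be normal with mean $0$, variance $\kappa$ and density $p$. In front of each station insert a *layer* that shifts the time of every customer by an independent copy of $W$. Negative shifts cause no difficulty, since the line is open.

If a layer moves the times $x$ to $y$, the height at $t$ changes by $\sum(\mathbf 1\{y\le t\}-\mathbf 1\{x\le t\})$. The flows remain Poisson, and a layer is reversible. We call the result the *viscous line*, and write $H_n^\kappa$ for its height after station $n$. Thus $H_n^0=H_n$.

**Lemma 5.** *Let $Z^\kappa=\sum_ja_jH^\kappa_{n_j}(t_j)$ be a finite sum with $\sum a_j=0$ and $0\le n_j\le n$. If $F$ has bounded first and second derivatives, then*
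$$|\mathrm EF(Z^\kappa)-\mathrm EF(Z^0)|\le\lambda\|F''\|_\infty\Big(\sum_j|a_j|\Big)^2\sqrt{n\kappa}.\tag{3.1}$$
*Also, $\operatorname{var}(H_n(t)-H_0(t'))\le\operatorname{var}(H^\kappa_n(t)-H^\kappa_0(t'))$ for all $t,t'$.*

*Proof.* Let layer $k$ shift each customer only with probability $\theta_k$. Write $Z$ for the resulting sum, and put $\Psi(\theta_1,\dots,\theta_n)=\mathrm EF(Z)$.

*An extra customer.* Suppose one arrival is added at station $k$. The queue is then larger by one until an extra service occurs, which happens at rate
$$d_k(t)=\mu_k(X_k(t)+1)-\mu_k(X_k(t)).$$
Given the line, place independent Poisson *marks* of intensity $d_k(t)\,dt$ at each station. They are unbounded in both directions, because $X_k$ keeps returning to zero. Give layer $k$ an independent variable $\zeta_k$, which is a copy of $W$ with probability $\theta_k$ and is zero otherwise.

A *forward path* adds $\zeta_k$ at layer $k$ and moves to the next mark at station $k$. A *backward path* moves to the previous mark and subtracts $\zeta_k$. These paths describe an extra customer in the line and in the reversed line respectively.

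Both maps are monotone. They are also dual: the last mark before $x$ is at most $t$ if and only if $x$ is at most the first mark after $t$.

Fix a layer $k$. Let $\Pi$ be the Poisson process of its pairs $(x,y)$ of entry and exit times. Given $\Pi$, the upstream and downstream parts are independent. They are generated by the reversed and the forward dynamics respectively. Adding a pair $(x,y)$ to $\Pi$ therefore has the same effect in law as adding a backward path from $x$ and a forward path from $y$.

Up to a common constant, the added path raises each height by one from the time at which it passes. The constant is irrelevant since $\sum a_j=0$. So, apart from ties, $Z$ becomes
$$Z+\sum_{i:\,n_i<k}a_i\mathbf 1\{x\le\sigma_i\}+\sum_{j:\,n_j\ge k}a_j\mathbf 1\{y\le\sigma_j\}.\tag{3.2}$$
Here $\sigma_j$ is the supremum of the times $y$ whose forward path leaves station $n_j$ by time $t_j$. By duality, $\sigma_i$ is the time at which the forward path leaving station $n_i$ at $t_i$ enters layer $k$. None of these variables involves $\zeta_k$.

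*The derivative in $\theta_k$.* By telescoping, the value of $F$ at (3.2) can be written as
$$f_1(x)+f_2(y)+\sum_{n_i<k\le n_j}c_{ij}\mathbf 1\{x\le\sigma_i\}\mathbf 1\{y\le\sigma_j\}.$$
The functions $f_1,f_2$ have finitely many steps. Each $c_{ij}$ is a mixed second difference of $F$ with steps $a_i$ and $a_j$, so $|c_{ij}|\le\|F''\|_\infty|a_ia_j|$.

We apply the perturbation formula for Poisson processes [15, Ch. 19]. It expresses $\partial\Psi/\partial\theta_k$ as $\lambda$ times the integral over $x$ of the expected difference between adding $(x,x+W)$ and adding $(x,x)$. The term $f_1$ cancels. The term $f_2$ contributes a multiple of $\mathrm EW=0$. The term indexed by $(i,j)$ contributes $c_{ij}$ times
$$\mathrm E_W\min(\sigma_i,\sigma_j-W)-\min(\sigma_i,\sigma_j)=-w(\sigma_j-\sigma_i),$$
where $w(z)=\mathrm E(W-|z|)^+\le\kappa p(z)$. Hence
$$\Big|\frac{\partial\Psi}{\partial\theta_k}\Big|\le\lambda\|F''\|_\infty\sum_{n_i<k\le n_j}|a_ia_j|\;\kappa\,\mathrm Ep(\sigma_j-\sigma_i).\tag{3.3}$$

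The perturbation formula requires finite intensity, so we justify its use. Split $Z$ into an upstream term, a downstream term, and a multiple of the net number of pairs crossing time $0$. In the first two terms, replace the flow at the layer outside $[-R,R]$ by an independent Poisson process.

The resulting sum depends on $\Pi$ only through a set of finite intensity. For it, (3.2) holds with each $\sigma$ truncated to $[-R,R]$. As $R\to\infty$, this resampling changes any measurable function of a Poisson process and independent noise by $o(1)$ in probability. For a square-integrable function it does so in $L^2$ as well.

Since $p$ is bounded and continuous, (3.3) follows in integrated form. Thus $\Psi$ is Lipschitz on $[0,1]^n$, and (3.3) holds almost everywhere.

*Summing over the layers.* Let $Y_{ij}$ be the time at which the forward path from $(n_i,t_i)$ leaves station $n_j$. When $\zeta_k\ne0$, the events $\{Y_{ij}>t_j\}$ and $\{\sigma_i+\zeta_k>\sigma_j\}$ agree almost surely. Since $\mathrm E[W\mathbf 1\{W>z\}]=\kappa p(z)$,
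$$\kappa\,\mathrm Ep(\sigma_j-\sigma_i)=\theta_k^{-1}\,\mathrm E\big[\zeta_k\mathbf 1\{Y_{ij}>t_j\}\big].$$
The indicator is the same for every $k$. The sum over $k$ is therefore at most
$$\Big\|\sum_k\zeta_k/\theta_k\Big\|\le\Big(\kappa\sum_{k=1}^n\theta_k^{-1}\Big)^{1/2}.$$
On the diagonal $\theta_k\equiv\theta$ this bound equals $\sqrt{n\kappa/\theta}$, whose integral over $[0,1]$ is $2\sqrt{n\kappa}$. Integrating (3.3) along parallel lines that approach the diagonal proves (3.1).

For the last assertion take $Z=H_n(t)-H_0(t')$ and $F$ convex. Then $c_{ij}\le0$, so $\Psi$ increases in each $\theta_k$. Let $F(z)$ increase to $z^2$, and note that the layers do not change $\mathrm EZ$. ∎

For either line, define the centred profiles
$$h_n(t)=H_n(t+\bar\tau_n)-\lambda(t+\bar\tau_n)+\bar m_n,\qquad \widehat h_N(r,x)=\frac{\varsigma}{A}\,h_{\lfloor rJ\rfloor}(-xL).$$
In the viscous line let $\tilde h_n$ be the profile after layer $n$, centred in the same way as $h_{n-1}$. Then $h_n=\tilde h_n-q_n$, where
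$$q_n(t)=X_n(t+\bar\tau_n)-m_n-\big(\tilde h_n(t+\tau_n)-\tilde h_n(t)\big).\tag{3.4}$$
For a Schwartz function $\psi$ it follows that
$$\int\psi\,(h_n-h_0)=\mathcal M_n(\psi)+\sum_{i=1}^n\int(p*\psi-\psi)h_{i-1}-\sum_{i=1}^n\int\psi q_i .\tag{3.5}$$

Here $\mathcal M_n(\psi)$ is a martingale. Its $i$th increment is the sum, over the times $x$ entering layer $i$, of the centred variables $\int_{x+W}^\infty\psi$. The variance of this increment is at most $\lambda\kappa\|\psi\|^2$. Each term of the middle sum has norm at most $C\kappa\|\psi'\|$. Lemma 9 in the appendix bounds the last sum. For $\kappa\ge1$ we obtain
$$\mathrm E\Big(\int\psi\,(h_n-h_0)\Big)^2\le C\big(n\kappa+n^{3/2}\kappa^{-1/2}\big)\|\psi\|^2+Cn^2\kappa^2\|\psi'\|^2.\tag{3.6}$$

We need two published results on the KPZ equation
$$\partial_rh=\nu\,\partial_x^2h+\tfrac14(\partial_xh)^2+2\sqrt\nu\,\Xi ,$$
where $\Xi$ is space-time white noise and the initial profile is $\mathfrak h(0,\cdot)$. Fix a smooth even probability density $\varrho$ supported in $[-1,1]$, and put $\varrho_\delta=\delta^{-1}\varrho(\cdot/\delta)$.

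The first is the uniqueness of energy solutions [12, Theorem 2.10 and Remarks 2.6, 2.7, 2.12]. Let $(h,\mathcal B)$ be a continuous process with values in the tempered distributions, with this initial profile and $\mathcal B_0=0$. Suppose that for every Schwartz function $\varphi$:

1. $\partial_xh_r$ is white noise of variance $2$ for each $r$.
2. $\mathcal B(\varphi)$ has zero quadratic variation, and $h_r(\varphi)-h_0(\varphi)-\nu\int_0^rh_s(\varphi'')\,ds-\mathcal B_r(\varphi)$ is a continuous martingale with quadratic variation $4\nu r\|\varphi\|^2$.
3. For each $R$, the reversed pair $(h_{R-r},\mathcal B_{R-r}-\mathcal B_R)$ has property 2 after differentiation in $x$.
4. $\mathcal B_r(\varphi)=\lim_{\delta\to0}\frac14\int_0^r\!\int\varphi\,[(\partial_xh_s*\varrho_\delta)^2-2\|\varrho_\delta\|^2]\,dx\,ds$.

Then $h$ has the law of $\mathfrak h^\nu$, the Cole–Hopf solution with the linear drift that equals $t/24$ in the standard normalization.

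The second result [22, Theorem 1.8] uses this same centring. Applied conditionally on the initial profile, it gives $\mathfrak h^\nu\to\mathfrak h$ in finite-dimensional distributions as $\nu\to0$.

**Lemma 6.** *Fix $\nu>0$ and take $\kappa=2\nu L^2/J$. For the viscous line, $\widehat h_N\to\mathfrak h^\nu$ in finite-dimensional distributions.*

*Proof.* Use (3.5) with $n=\lfloor rJ\rfloor$ and $\psi(t)=\varsigma\varphi(-t/L)/(AL)$. Then $\kappa\asymp\sqrt N$ and $\|\psi\|^2=2\|\varphi\|^2/(\lambda L^2)$.

The conditional variance of an increment of $\mathcal M$ is a Poisson sum. It equals $\lambda\kappa\|\psi\|^2(1+o(1))$ in $L^2$. The fourth moment of the increment is $O(J^{-2})$. Hence $\mathcal M$ converges to a Brownian motion with variance $4\nu\|\varphi\|^2$ per unit time.

By Taylor's formula, the middle sum in (3.5) equals $\nu\int_0^r\widehat h_N(s,\cdot)(\varphi'')\,ds+o(1)$. Its increments have norm $O(|r-r'|)$.

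Let $\mathcal B^N_r(\varphi)$ be the last term of (3.5), including its sign. By (A.1), for $r,r'\in J^{-1}\mathbb Z$,
$$\mathrm E\big(\mathcal B^N_r(\varphi)-\mathcal B^N_{r'}(\varphi)\big)^2\le C\big(|r-r'|^{3/2}+N^{-1/2}|r-r'|\big).$$
On bounded intervals this is at most $C|r-r'|^{4/3}$. So all three terms are tight after linear interpolation, and every limit of $\mathcal B^N(\varphi)$ has zero quadratic variation. Mitoma's criterion gives tightness in the tempered distributions.

Consider a limit point. Property 1 is the central limit theorem for Poisson processes. Property 2 follows from the above, since the martingales are bounded in $L^2$. Read backwards, the chain has the same layers, and the increments across stations change sign. The same computation therefore gives property 3.

For property 4 apply (A.2) with $D=\delta L$. The mean square error is at most $C\delta+o(1)$. The functional $Q_i^D$ in that estimate satisfies
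$$Q_i^D=I_1(\varrho_D)^2-\lambda\|\varrho_D\|^2-I_1(\varrho_D^2).$$
At the point $-xL$, the first two terms together equal $(A/L)^2[(\partial_x\widehat h_N*\varrho_\delta)^2-2\|\varrho_\delta\|^2]$, up to $o(N^{-1})$ in $L^1$. The third is $O(N^{-3/2})$ in $L^2$ and is negligible.

The $\gamma_i$ are bounded and $N$-periodic, and $N=o(J)$. In the limit they may therefore be replaced by their average $\bar\gamma_N/N$. By (2.4) the resulting coefficient is $1/4$, which proves property 4.

Finally, $\widehat h_N(r,x)$ differs from its average against $\varrho_\delta(\cdot-x)$ by $O(\sqrt\delta)$ in $L^2$. Hence point values converge too. ∎

*Proof of Proposition 3.* Take a finite linear combination of values of $\widehat h_N$. Since $\widehat h_N(0,0)=0$, we may assume that its coefficients add to zero. By (3.1), its characteristic functions in the original and the viscous line differ by at most
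$$CA^{-2}\sqrt{J\kappa}\le C\sqrt\nu,$$
with $C$ independent of $\nu$. Let $N\to\infty$ and then $\nu\to0$. This gives $\widehat h_N\to\mathfrak h$ in finite-dimensional distributions for the original line.

For tightness, put $V(t)=\operatorname{var}(h_n(t)-h_0(0))$. The covariance of $h_n-h_0$ at $t$ and $t'$ is
$$\tfrac12V(t-t')+\tfrac12V(t'-t)-\lambda|t-t'|.$$
By Lemma 5, adding layers increases this covariance. So (3.6) also holds for the original line when $\psi\ge0$. Choosing $\kappa=n^{1/3}$ gives, for every $i$ and for $D$ at least a constant multiple of $n^{2/3}$,
$$\mathrm E\big(\varrho_D*(h_{i+n}-h_i)(t)\big)^2\le Cn^{4/3}/D.$$

Take $n=2^j\le J$, and put $\epsilon=n/J$ and $D=\epsilon^{1/10}L$. There are $O(\epsilon^{-11/10})$ pairs $(i,t)\in n\mathbb Z\times D\mathbb Z$ with $|i|\le RJ$ and $|t|\le RL$.

Over these pairs, the largest smoothed difference has second moment $O(\epsilon^{2/15}N)$. The largest oscillation of the centred Poisson process $h_i$ on $[t-D,t+D]$ has mean $O(\epsilon^{1/40}\sqrt N)$, by Doob's inequality with $44$th moments. Therefore
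$$\mathrm E\max_i\sup_{|t|\le RL}|h_{i+n}(t)-h_i(t)|\le C\epsilon^{1/40}A.$$
These bounds are summable over dyadic $n$. Together with Donsker's theorem at each fixed level, they show that $\widehat h_N$ is asymptotically equicontinuous on compact subsets of $\mathbb R^2$.

In (2.5) we have $n=rJ+O(N)$ and $t-\bar\tau_n=-xL+O(1)$. Hence $\mathfrak h_N^{\rm op}-\widehat h_N\to0$ locally uniformly in probability. ∎

## 4 Proof of Theorem 1: the closed line

Write $\operatorname{osc}f=\sup f-\inf f$. The time origin plays no role below, since a cyclic relabelling of the stations preserves (2.1) and (2.2).

**Lemma 7.** *In the stationary closed line, $\mathfrak h_N(r,\cdot)-\mathfrak h_N(r,0)$ converges in law to $B$. For each $\theta$, the quantity $\mathrm E\exp(\theta\operatorname{osc}\mathfrak h_N(r,\cdot))$ does not depend on $r$ and stays bounded as $N\to\infty$.*

*Proof.* By (2.1), the $\xi_n$ have uniformly exponential tails, and their masses at $0$ and $1$ are bounded below. The local central limit theorem therefore applies to their sums.

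Consider an arc that omits a fixed fraction of the stations. On it, the conditioned law has a bounded density with respect to the product law. This density converges to the corresponding ratio of normal densities.

Since $\operatorname{var}\xi_n=\lambda\tau_n$, Donsker's theorem gives the bridge limit on each such arc. Doob's inequality bounds the exponential moments there. Two such arcs cover the circle. ∎

For small $\varepsilon>0$ put $\eta=\varepsilon^{1/5}$ and $\ell=\varepsilon^{1/2}$. Call a continuous $1$-periodic function $f$ *regular* if
$$|f(x)-f(y)|\le\eta(1+|x-y|/\ell)\quad\text{for all }x,y.$$
Call a pair $(f,g)$ *good* if both functions are regular and $\operatorname{osc}(f+g)\ge\varepsilon^{1/6}$. By the standard modulus and small-ball estimates, two independent bridges form a good pair with probability $1-o(\varepsilon)$.

Let $x_0\in[0,1)$ be the first minimizer of $f+g$, and define
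$$\Theta(f,g)=\max_{x,y\in[x_0,x_0+1]}\{f(x)+\mathcal L(x,0;y,\varepsilon)+g(y)\}.$$
The law of $\mathcal L(\cdot,0;\cdot,\varepsilon)$ is symmetric in its two arguments [5, Lemma 10.2]. Hence
$$\Theta(f,g)\overset{d}{=}\Theta(g,f).\tag{4.1}$$

**Lemma 8.** *Start the closed line from deterministic states such that $\mathfrak h_N(0,\cdot)\to f$ uniformly, where $f$ is regular. The following bounds hold, with $o(\varepsilon)$ uniform in $f$ and $g$.*

*(a)* $\displaystyle\limsup_N\Pr\Big\{\sup_{r\le\varepsilon}\|\mathfrak h_N(r,\cdot)-f\|_\infty\ge10\eta\Big\}=o(\varepsilon)$.

*(b) If $(f,g)$ is good, then for each real $\theta$,*
$$\limsup_N\big|\mathrm Ee^{i\theta\langle\mathfrak h_N(\varepsilon,\cdot),g\rangle}-\mathrm Ee^{i\theta\Theta(f,g)}\big|=o(\varepsilon).$$

*Proof.* We trap the closed line between two open lines.

*The barriers.* Fix a cut point $x_0\in[0,2)$ and $0<\delta<\eta/3$. Put
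$$b(x)=\eta\,\big(20-\operatorname{dist}(x,x_0+\mathbb Z)/\ell\big)^+ .$$
Take two open lines. Condition their initial increments on $[x_0-1,x_0+2]$, and add constants to their heights, so that on this interval their initial fields lie within $\delta+o(1)$ of $f+b+2\delta$ and $f-b-2\delta$ respectively.

The conditioning events have positive limiting probability. They are continuity sets for all but countably many $\delta$. By Proposition 3, each of the two fields $\mathfrak h_N^\pm$ converges to
$$\mathfrak h^\pm(r,y)=\max_x\{f^\pm(x)+\mathcal L(x,0;y,r)\},$$
where $f^\pm$ is the correspondingly conditioned Brownian motion.

By [5, Corollary 10.7], for all $\mathbf u=(x,0;y,r)$,
$$\Big|\mathcal L(\mathbf u)+\frac{(x-y)^2}r\Big|\le C_*\,r^{1/3}\log^{4/3}\!\Big(\frac{2(|\mathbf u|+2)}r\Big)\log^{2/3}(|\mathbf u|+2),$$
where $\Pr\{C_*>v\}\le Ce^{-v^{3/2}/C}$. Write $z=|x-y|/\ell$. With probability $1-o(\varepsilon)$, for all $r\le\varepsilon$, $y\in[x_0-\frac12,x_0+\frac32]$ and $x\in\mathbb R$,
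$$\big|\mathcal L(x,0;y,r)+(x-y)^2/r\big|\le\eta(1+z),\qquad |f^\pm(x)-f^\pm(y)|\le3\eta(1+z).$$
The second bound uses that $f^\pm$ is an unconditioned Brownian motion outside $[x_0-1,x_0+2]$.

Since $(x-y)^2/r\ge z^2$, the expression being maximized is at most $f^\pm(y)+4\eta(1+z)-z^2$. At $x=y$ it is at least $f^\pm(y)-\eta$. On this event, therefore,
$$|\mathfrak h^\pm(r,y)-f^\pm(y)|\le5\eta,\quad\text{and every maximizer satisfies }|x-y|\le\ell.\tag{4.2}$$
Apart from an event of limiting probability $o(\varepsilon)$, the following then hold for $r\le\varepsilon$.

- Within distance $\ell$ of $x_0$ and $x_0+1$, we have $\mathfrak h_N^+\ge f+13\eta$ and $\mathfrak h_N^-\le f-13\eta$.
- At points of $[x_0,x_0+1]$ where $b=0$, we have $|\mathfrak h_N^\pm-f|\le7\eta$.

*The coupling.* At time $t$, the $N$ stations with $t+x_0L<\bar\tau_n\le t+(x_0+1)L$ are distinct modulo $N$. In both open lines, give these stations the clocks of the closed line, and use independent clocks elsewhere. Each open line keeps its law.

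Let $r^*$ be the first time at which $\|\mathfrak h_N(r,\cdot)-f\|_\infty\ge10\eta$. Before $r^*\wedge\varepsilon$, the first property above orders the three heights at the station just upstream of the moving window. It also orders them at each station about to enter the window. The comparison principle gives
$$\mathfrak h_N^-\le\mathfrak h_N\le\mathfrak h_N^+\quad\text{on }[0,r^*\wedge\varepsilon]\times[x_0,x_0+1].\tag{4.3}$$

Carry out this construction for two cut points at distance $\frac12$. The two sets on which $b=0$ cover the circle. If $r^*\le\varepsilon$, the second property would give $\|\mathfrak h_N(r^*,\cdot)-f\|_\infty\le7\eta$, which is impossible. This proves (a).

For (b), cut at the minimizer $x_0$ of $f+g$. By (4.3), the variable $\langle\mathfrak h_N(\varepsilon,\cdot),g\rangle$ lies between two variables that converge in law to
$$\Theta^\pm=\max_{y\in[x_0,x_0+1]}\{\mathfrak h^\pm(\varepsilon,y)+g(y)\}.$$
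By (4.2), the function maximized here is within $26\eta$ of $f+g$. Within distance $21\ell$ of the endpoints, $f+g\le\min(f+g)+44\eta$.

For small $\varepsilon$ we have $\varepsilon^{1/6}>100\eta$, so no maximizing $y$ is that close to an endpoint. The corresponding $x$ then lies in $[x_0,x_0+1]$ and has $b(x)=0$. The same argument applies to $\Theta(f,g)$. Consequently $|\Theta^\pm-\Theta(f,g)|\le3\delta$ with probability $1-o(\varepsilon)$.

Let $\delta\to0$. Every subsequential limit of the distribution function of $\langle\mathfrak h_N(\varepsilon,\cdot),g\rangle$ is then uniformly within $o(\varepsilon)$ of that of $\Theta(f,g)$. The latter variable lies in a fixed interval of length $10\eta$ with probability $1-o(\varepsilon)$. Integration by parts gives (b). ∎

*Proof of Proposition 4.* We first bound exponential moments. Let $\mathfrak h_N^\flat$ be the field started from $H_n=-\lfloor\bar m_n\rfloor$; its initial profile tends to $0$. Let $U_N^+(r)$ and $U_N^-(r)$ be the maximum and minimum of $\mathfrak h_N^\flat(r,\cdot)$.

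The comparison principle gives the following bound. After any stopping time, the maximum of the field increases in time $r$ by at most an independent copy of $U_N^+(r)$, plus $2/A$. The analogous lower bound holds for the minimum.

Apply Lemma 8(a), with $f=0$, at the successive passage times of the maximum over multiples of $11\eta$. Do the same for the minimum. For small $\varepsilon$ and large $N$ this gives
$$\Pr\Big\{\sup_{r\le\varepsilon}\|\mathfrak h_N^\flat(r,\cdot)\|_\infty>11\eta k\Big\}\le2\cdot2^{-k},\qquad k\ge1.$$
Here $\eta$ can be made arbitrarily small. Splitting $[0,r]$ into intervals of length at most $\varepsilon$ shows that every exponential moment of $U_N^\pm(r)$ stays bounded as $N\to\infty$.

Now run the stationary line with the same clocks. Then
$$|Z_N(r)-U_N^\pm(r)|\le\operatorname{osc}\mathfrak h_N(0,\cdot)+\operatorname{osc}\mathfrak h_N(r,\cdot)+\|B\|_\infty+2/A.\tag{4.4}$$
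By Lemma 7, the exponential moments of $Z_N(r)$ stay bounded too.

To prove convergence and universality, take any two sequences of lines satisfying (2.1) and (2.2), not necessarily of equal lengths. Let $\mathfrak f$ and $\mathfrak g$ be their stationary fields, taken independent. We transfer running time from one to the other. With $\varepsilon=r/k$, put
$$\chi_j=\mathrm E\exp\big(i\theta\langle\mathfrak f(j\varepsilon,\cdot),\mathfrak g(r-j\varepsilon,\cdot)\rangle\big),\qquad 0\le j\le k.$$

To compare $\chi_j$ with $\chi_{j+1}$, condition on $\mathfrak f(j\varepsilon,\cdot)$ and $\mathfrak g(r-(j+1)\varepsilon,\cdot)$. Their values at $x=0$ contribute a common factor of modulus one. After these values are subtracted, the two profiles converge in law to independent bridges $(f,g)$. By Skorokhod's representation we may treat this convergence as almost sure. The pair $(f,g)$ is good with probability $1-o(\varepsilon)$.

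In $\chi_{j+1}$ the first profile runs for a further time $\varepsilon$, and in $\chi_j$ the second does. Lemma 8(b) and (4.1) give $\limsup|\chi_{j+1}-\chi_j|=o(\varepsilon)$, uniformly in $j$. Summing over $j$ and letting $k\to\infty$ shows that $\chi_k-\chi_0\to0$.

By Lemma 7, $\chi_k$ and $\chi_0$ are, up to $o(1)$, the characteristic functions of $Z_N(r)$ for the two sequences. The sequences were arbitrary, so all subsequential limits coincide. ∎

*Proof of Theorem 1.* It remains to let $r\to\infty$ uniformly in $N$. Put
$$v_N=\frac{\varsigma T(\lambda^*-\lambda)}A,\qquad \sigma_N^2=\frac{T\lambda^*\mathcal D}{A^2},\qquad \Lambda_N(\theta)=T\big(\Lambda(\alpha)-\alpha\lambda\big)\quad\text{with }\alpha=\frac{\varsigma\theta}A.$$
These are the long-run mean, variance and cumulant generating function of $\mathfrak h_N(r,0)$ per unit of $r$.

*(a)* Compare a state $H$ with an independent stationary state. The comparison principle shows that $|G(H)-H_0|$ is at most the oscillation of $n\mapsto H_n+\bar m_n$ plus the stationary mean of that oscillation.

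The martingale $G(H(t))-G(H(0))-\lambda^*t$ has variance exactly $\lambda^*\mathcal Dt$. Lemma 7 therefore gives
$$|\mathrm EZ_N(r)-v_Nr|\le C,\qquad \Big|\sqrt{\operatorname{var}Z_N(r)}-\sigma_N\sqrt r\Big|\le C,$$
with $C$ independent of $r$ and of large $N$. Let $N\to\infty$ using Proposition 4, and then let $r\to\infty$. It follows that $v_N\to v$ and $\sigma_N\to\sigma$, where $v$ and $\sigma$ do not depend on the sequence of lines. In particular $\lambda^*/\lambda\to1$ and
$$\mathcal D=\big(\sigma^2/\sqrt2+o(1)\big)|S|.$$

To find the constant, take identical single-server stations of unit rate. The stations are then the particles of an exclusion process on $N+M$ sites, and the customers are the holes. The formula of [7] reads
$$\lambda^*\mathcal D=\frac{(2N+2M-3)!}{(2N-1)!\,(2M-1)!}\left[\frac{(N-1)!\,M!}{(N+M-1)!}\right]^2.$$
(For $N=2$ and $M\to\infty$ this gives the $2/3$ of [19].) For $M=N$ we have $\lambda=\frac12$ and $S=\sqrt{2/N}$. Stirling's formula gives $\mathcal D\sim\sqrt{\pi/(8N)}$. Hence $\sigma^2/\sqrt2=\sqrt\pi/4$.

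*(b)* Let $\theta>0$. Applying the comparison principle on successive intervals of length $r$ gives
$$\log\mathrm Ee^{\theta(U_N^-(r)-2/A)}\le r\Lambda_N(\theta)\le\log\mathrm Ee^{\theta(U_N^+(r)+2/A)}.$$
For $\theta<0$ the two bounds change places.

Put $\Gamma_r(\theta)=r^{-1}\log\mathrm Ee^{\theta Z(r)}$. For $a>1$, Hölder's inequality, (4.4), Lemma 7 and Proposition 4 give
$$a\Gamma_r(\theta/a)-\frac{C_{a,\theta}}r\le\liminf_N\Lambda_N(\theta)\le\limsup_N\Lambda_N(\theta)\le\frac{\Gamma_r(a\theta)}a+\frac{C_{a,\theta}}r.\tag{4.5}$$

The right side at $r=1$ bounds the left side for every $r$. Since $\Gamma_r(0)=0$, the convex functions $\Gamma_r$ with $r\ge1$ are therefore locally uniformly bounded. Along a sequence $r\to\infty$ they converge to a finite convex function $\Gamma$.

Letting $a\downarrow1$ in (4.5) shows that $\Lambda_N\to\Gamma$ pointwise, for every sequence of lines. Consequently
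$$T\big(\Lambda(\alpha)-\alpha\lambda^*\big)=\Lambda_N(\theta)-\theta v_N\to\Gamma(\theta)-\theta v.$$
This is (b), with $z=-2\sqrt\pi\,\theta$ and $\mathcal G(z)=4\sqrt\pi\,(\Gamma(\theta)-\theta v)$. ∎

## 5 Conclusion

For a single finite queue, balancing lowers the variance-to-mean ratio of the output by a bounded factor. In a long closed line without a bottleneck the ratio tends to zero. Its leading term is determined by two cumulants of the product-form distribution, and the same cumulants fix the scale of the large deviations of the output. By (1.2), the ratio would be $1/N$ if every station had the same constant influence on the output. The larger order $N^{-1/2}$ shows that the influences fluctuate strongly, even when the stations are identical.

Several questions remain. The proof gives no rate of convergence, and the QED formula of Section 2 is an iterated limit. We have not treated the degenerate case $K_3=K_2$, or the transition in which one station becomes a bottleneck. Lines with blocking or general service times usually have no product form, so Section 3 does not apply to them. We expect the same function $\mathcal G$ there.

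## A Estimates for functionals of Poisson processes

We work in the viscous line, in the time frame of $\tilde h_i$. Let $I_k$ denote the $k$-fold Wiener–Itô integral with respect to the compensated input of station $i$ [15, Ch. 18]. Put $Q_i^D(t)=I_2\big(\varrho_D(\cdot-t)^{\otimes2}\big)$.

The second estimate below is a version of the second-order Boltzmann–Gibbs principle of [10]. Its proof uses the forward–backward martingale decomposition described in [14].

**Lemma 9.** *For $\kappa\ge1$, $D\ge1$, $n\ge1$ and every Schwartz function $\psi$,*
$$\mathrm E\Big(\sum_{i=1}^n\int\psi q_i\Big)^2\le Cn\big(1+\sqrt{n/\kappa}\,\big)\|\psi\|^2,\tag{A.1}$$
$$\mathrm E\Big(\sum_{i=1}^n\int\psi\,\big(q_i-\tfrac12\gamma_iQ_i^D\big)\Big)^2\le Cn\Big(1+\frac{D+\log n}\kappa\Big)\|\psi\|^2.\tag{A.2}$$
*The constant depends only on $c$, $k_0$ and $\varrho$.*

*Proof.* *Localization.* Start station $i$ empty at time $-l$, with the same arrivals and clock. This queue agrees with the stationary one as soon as the latter has emptied. By (2.1), the time needed has a uniformly exponential tail.

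Hence $q_i(0)=\sum_{l\ge1}R_l$, where $R_l$ is centred, depends only on arrivals and clock points in $[-l,l]$, and satisfies $\|R_l\|\le Ce^{-l/C}$. In particular $\|\int\psi q_i\|\le C\|\psi\|$.

Replace each $q_i$ by its conditional mean given the input of station $i$. The errors are martingale differences, so they contribute at most $Cn\|\psi\|^2$. Expand the conditional mean of $q_i(0)$ as $\sum_{k\ge1}I_k(w_k)$. The localization shows that $\int(1+|y|)|w_k(y)|\,dy\le C$ for $k=1,2$.

Change the input rate to $\lambda+v$, keeping the constants in (3.4) fixed. The mean of $q_i(0)$ becomes $m_i(\lambda+v)-m_i-\tau_iv$. We can also compute it from the likelihood ratios on $[-l,l]$, whose norms are $e^{lv^2/\lambda}$. For small $v$ this gives $\sum_kv^k\int w_k$. Comparing coefficients,
$$\int w_1=0,\qquad \int w_2=\gamma_i/2.\tag{A.3}$$

*Sums over stations.* Let $P$ be the transition operator of a layer. It is self-adjoint on Poisson $L^2$, and it acts on $I_k(w)$ by convolving each variable of $w$ with $p$. Define the seminorm
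$$[V]^2=\sum_{j=0}^{n-1}\mathrm E\big[V\,P^{2j}V\big].$$
Let $\mathcal A_i^-$ and $\mathcal A_i$ be the flows before and after layer $i$. We claim that, for square-integrable functionals $V_i$,
$$\Big\|\sum_{i=1}^nV_i(\mathcal A_i)\Big\|\le3\sqrt n\,\max_i\,[V_i].\tag{A.4}$$

To see this, put $f_i=\sum_{j<n}P^{2j}V_i$. Then
$$V_i(\mathcal A_i)=\{f_i(\mathcal A_i)-Pf_i(\mathcal A_i^-)\}+\{Pf_i(\mathcal A_i^-)-P^2f_i(\mathcal A_i)\}+P^{2n}V_i(\mathcal A_i).$$
The first terms are forward martingale differences, and the second are backward martingale differences. Each has variance at most $\mathrm E[f_i(1-P^2)f_i]\le[V_i]^2$. Also $n\|P^{2n}V_i\|^2\le[V_i]^2$. This proves (A.4).

It remains to bound the seminorm of each part of the expansion.

*Orders $k\ge3$.* Let $V$ be the contribution of these orders of $R_l$, shifted in time and integrated against $\psi$. For $j\ge1$, let $\vartheta(t)$ be the norm of Gaussian convolution with variance $2j\kappa$, as an operator from $L^2[t-l,t+l]$ to $L^2[-l,l]$. Bounding its kernel gives
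$$\vartheta\le\min\big(1,Cl/\sqrt{j\kappa}\,\big),\qquad \int\vartheta(t)\,dt\le Cl^2.$$
On order $k$ the corresponding norm is $\vartheta(t)^k\le\vartheta(t)^3$. Thus
$$\mathrm E[VP^{2j}V]\le\|\psi\|^2\|R_l\|^2\int\vartheta^3\le\frac{Cl^4}{j\kappa}\|\psi\|^2\|R_l\|^2.$$
For $j=0$ the bound is $Cl\|\psi\|^2\|R_l\|^2$. Sum over $j$, and use the triangle inequality in $l$. The orders $k\ge3$ then have squared seminorm at most $C(1+\kappa^{-1}\log n)\|\psi\|^2$.

*Orders $k=1,2$.* For $V=\int\psi(t)I_k(w(\cdot-t))\,dt$, Plancherel's identity gives
$$[V]^2\le\|V\|^2+C\int|\hat\psi(\omega_1+\dots+\omega_k)|^2\,|\hat w(\omega)|^2\min\Big(n,\frac1{\kappa|\omega|^2}\Big)d\omega .$$
In each case below, $\|V\|^2\le C\|\psi\|^2$.

- For $w=w_1$, (A.3) gives $|\hat w|\le C|\omega|$. The integral is at most $C\|\psi\|^2/\kappa$.
- For $w=w_2$ we have $|\hat w|\le C$. The integral is at most $C\sqrt{n/\kappa}\,\|\psi\|^2$.
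- For $w=w_2-\frac12\gamma_i\varrho_D^{\otimes2}$, (A.3) gives $|\hat w|\le C\min(1,D|\omega|)$. The integral is at most $CD\|\psi\|^2/\kappa$.

Inserting these bounds into (A.4) proves (A.1) and (A.2). ∎
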